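\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tM}{\widetilde{\mathbb{M}}^2}

\title{The best constant in the noncommutative Doob inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in Junge's noncommutative Doob inequality for every exponent.
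For $1<p\le 2$, it is $\sec^2(\pi/2p)$; for $p \ge 2$, it is known to be the classical constant $p/(p-1)$.
For $p<2$, only its order of growth as $p\to1$ was previously known.
The proof is an It\^o-type calculation for a function of two noncommuting variables that is defined by a concave variational problem and has adapted derivatives.
As applications, we show that for $r\ge4$, the best constant is $\csc(\pi/r)$ in the noncommutative Stein inequality, in the conditioned square function inequality, and in the lower Burkholder--Davis--Gundy inequality of Jekel, Kemp, and Nikitopoulos.

\medskip
\noindent\textbf{Keyphrases:} noncommutative martingale, Doob's maximal inequality, best constant, quadratic variation, Stein's inequality, triangular truncation
\end{abstract}

\tableofcontents

\section{Introduction}

Doob's maximal inequality is among the first theorems one learns about martingales.
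It says that if $1<p<\infty$ and $x$ is a random variable on a filtered probability space, then
\begin{equation}\label{eq.clDoob}
\Big\|\sup_n\big|\E[x\mid\mathcal{F}_n]\big|\Big\|_p\le\frac{p}{p-1}\norm{x}_p,
\end{equation}
and no smaller constant works \cite{Doob,Osekowski}.
In a von Neumann algebra, the left-hand side has no literal meaning, since even two positive matrices usually have no least upper bound.
Cuculescu \cite{Cuculescu} found a substitute for the weak-type version of \eqref{eq.clDoob} in 1971.
The $L^p$ version came three decades later, after Pisier and Xu \cite{PX} had founded the $L^p$ theory of noncommutative martingales.
Junge \cite{Junge} proved that for each positive $x\in L^p$, there is one operator $y$ satisfying
\begin{equation}\label{eq.NCDoob}
\E[x\mid\cA_n]\le y\ \text{ for all } n\qquad\text{and}\qquad\norm{y}_p\le C_p\norm{x}_p.
\end{equation}
His theorem is a starting point of noncommutative maximal ergodic theory \cite{JX2007}.

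Junge and Xu \cite{JX2005} then discovered that the constant is not the classical one: the best $C_p$ has order $(p-1)^{-2}$ as $p\to1$.
Their lower bound comes from the triangular truncation of matrices.
The optimal orders in the related inequalities of Stein and Burkholder were studied in \cite{JX2005,Randrianantoanina} and, most recently, in \cite{JOWZ}.
Exact values have been harder to obtain.
Sukochev and Zhou \cite{SZ} proved the dual form of \eqref{eq.NCDoob} with the classical constant in the range corresponding to $p\ge2$.
Long \cite{Long} has recently determined the sharp constants for the noncommutative Hilbert transform and Riesz projection; the latter is $\csc(\pi/r)$ on $L^r$.
To our knowledge, the best constant in \eqref{eq.NCDoob} has not been determined for any $p\in(1,2)$, which is precisely the range in which noncommutativity affects it.

In this paper, we determine it for all such $p$.
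The answer, $\sec^2(\pi/2p)$, says that the triangular example of Junge and Xu is the worst case among all filtrations.
Our method is modeled on the martingale approach to noncommutative stochastic calculus of Jekel, Kemp, and Nikitopoulos \cite{JKN}.

Section \ref{sec.phil} explains the strategy, and Section \ref{sec.main} states the results.
Section \ref{sec.prelim} collects background facts and one scalar estimate.
Section \ref{sec.pot}, the core of the paper, constructs the function to which we apply stochastic calculus.
The upper bounds are deduced in Section \ref{sec.upper} and shown to be optimal in Section \ref{sec.sharp}.
Appendix \ref{sec.nota} indexes the notation.

\subsection{Philosophy of the approach}\label{sec.phil}

We begin with a classical argument of Garsia and Neveu \cite{Garsia}.
Let $q$ be the exponent conjugate to $p$.
By duality, Doob's inequality compares $A_N=\sum_{n\le N}\E[a_n\mid\mathcal{F}_n]$ with $B=\sum_{n\le N}a_n$ in $L^q$, where $a_n\ge0$.
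If $K$ is any positive, adapted, increasing process, then
\begin{equation}\label{eq.test}
\sum_n\E[K_n\,\Delta A_n]=\sum_n\E[K_na_n]\le\E[K_NB].
\end{equation}
For $K_n=A_n^{q-1}$, the chain rule bounds the left-hand side below by $\E[A_N^q]/q$, and H\"older's inequality yields $\norm{A_N}_q\le q\norm{B}_q$.

Inequality \eqref{eq.test} remains true for operators.
When $q\le2$, so does the rest of the argument, because $t^{q-1}$ is operator monotone.
When $q>2$, however, $A_n^{q-1}$ need not increase, and another test process is needed.

The idea we take from \cite{JKN} is that It\^o's formula does not belong to functional calculus.
It applies to general maps of several noncommuting variables, provided that their derivatives are adapted.
It is proved by Taylor expansion along fine partitions, with no probabilistic input beyond the martingale property.
We use this freedom to replace $\E[A^q]$ with a function $G(A,K)$ of both processes and to let $G$ dictate how $K$ moves.
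The tasks are as follows.
\begin{enumerate}
\item Define $G$ so that its derivative at a point of a subalgebra lies in that subalgebra.
\item Show that $K$ can be raised, without changing $G$, until it dominates the derivative of $G$ in $A$. Then ``$\dd G\le\E[K\,\dd A]$.''
\item Bound $G(A,K)$ below by $\cos^2(\pi/2p)\norm{K}_p\norm{A}_q$.
\end{enumerate}
We do not claim that our $G$ is $C^2$, so we cannot quote the It\^o formula of \cite{JKN}.
We prove the one-sided Taylor estimate we need directly.

For scalars, $G$ is essentially a Legendre transform of $w_1^p+w_2^p$, viewed as a function of the coefficients of the quadratic polynomial with roots $w_1$ and $w_2$.
When the roots are complex conjugates, this is the harmonic function $2\operatorname{Re}w^p$ familiar from the work of Pichorides \cite{Pichorides} and Hollenbeck--Verbitsky \cite{HV}.
It extends to operator coefficients because it can be written as an integral of the logarithm of the polynomial.

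\subsection{Summary of main results}\label{sec.main}

Throughout, $(\cA,\E)$ is a $\mathrm{W}^*$-probability space, i.e., a von Neumann algebra with a faithful normal tracial state.
Unless time is continuous, $(\cA_n)_{n\ge0}$ is an increasing sequence of unital von Neumann subalgebras, and $\E_n\coloneqq\E[\,\cdot\mid\cA_n]$.
A constant is called \textbf{best} if no smaller one works for all such spaces and filtrations.

\begin{thm}[Sharp noncommutative Doob inequality]\label{thm.Doob}
Let $1<p\le2$.
If $x\in L^p(\cA)$ is positive, then there exists a $y\in L^p(\cA)$ such that $\E_n[x]\le y$ for all $n$ and
\[
\norm{y}_p\le\frac{1}{\cos^2(\pi/2p)}\norm{x}_p.
\]
The constant is best, even among matrix algebras.
\end{thm}

In particular, the best constant in \eqref{eq.NCDoob} is asymptotic to $4\pi^{-2}(p-1)^{-2}$ as $p\to1$.
At $p=3/2$, it is $4$, while the classical constant is $3$.
To state the dual result for all exponents at once, define
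\[
c_q\coloneqq\begin{cases}q&\text{if }1<q\le2,\\ \csc^2(\pi/2q)&\text{if }2\le q<\infty.\end{cases}
\]

\begin{thm}[Sharp dual Doob inequality]\label{thm.dual}
If $1<q<\infty$ and $a_0,\ldots,a_N\in L^q(\cA)$ are positive, then
\[
\Big\|\sum_{n}\E_n[a_n]\Big\|_q\le c_q\Big\|\sum_{n}a_n\Big\|_q,
\]
and $c_q$ is best.
\end{thm}

The case $q\le2$ is due to Sukochev and Zhou \cite{SZ}; the case $q>2$ is our contribution.
We give two applications.

\begin{thm}[Sharp square function inequalities]\label{thm.square}
The following inequalities hold, and their constants are best.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item\label{item.Stein} If $r\in(1,4/3]\cup[4,\infty)$ and $z_0,\ldots,z_N\in L^r(\cA)$, then
\[
\Big\|\Big(\sum_n\E_n[z_n]\,\E_n[z_n]^*\Big)^{\frac12}\Big\|_r\le\frac{1}{\sin(\pi/r)}\Big\|\Big(\sum_nz_nz_n^*\Big)^{\frac12}\Big\|_r.
\]
\item\label{item.cond} If $4\le r<\infty$ and $(x_n)_{n=0}^N$ is an $L^r$-martingale, then
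\[
\Big\|x_0x_0^*+\sum_{n=1}^N\E_{n-1}[\Delta x_n\,\Delta x_n^*]\Big\|_{\frac r2}^{\frac12}\le\frac{1}{\sin(\pi/r)}\norm{x_N}_r.
\]
\end{enumerate}
\end{thm}

For the second application, let $(\cA_t)_{t\ge0}$ be a filtration in continuous time.
As in \cite{JKN}, write $\tM$ for the set of locally uniform $L^2$-limits of operator-norm-continuous martingales.
For $M\in\tM$, the quadratic variation $\int_0^t\dd M(s)\,\dd M^*(s)$ is constructed in \cite[\S5]{JKN} as the $L^1$-limit of the sums $\sum\Delta M\,\Delta M^*$ over partitions of $[0,t]$.

\begin{thm}[Sharp lower Burkholder--Davis--Gundy inequality]\label{thm.BDG}
If $4\le r<\infty$ and $M\in\tM$ is an $L^r$-martingale, then
\[
\Big\|M(0)M(0)^*+\int_0^t\dd M(s)\,\dd M^*(s)\Big\|_{\frac r2}^{\frac12}\le\frac{1}{\sin(\pi/r)}\norm{M(t)}_r\qquad(t\ge0).
\]
The constant is best, even among matrix-valued Brownian stochastic integrals.
\end{thm}

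The column versions of these inequalities follow by taking adjoints.
Unlike Theorem \ref{thm.dual}, the two applications do not cover all exponents.
We do not determine the best constant in Stein's inequality for $4/3<r<4$ ($r\ne2$), or in Theorem \ref{thm.BDG} for $2<r<4$.

\section{Preliminaries}\label{sec.prelim}

\subsection{Noncommutative probability}

We identify scalars with multiples of $1\in\cA$, write $\norm{\cdot}$ for the operator norm, and set $\Delta x_n\coloneqq x_n-x_{n-1}$.
Recall that inversion reverses the order of positive invertible operators.
On such operators, the function $X\mapsto\E[\log X]$ has first and second derivatives $\E[X^{-1}H]$ and $-\E[(X^{-1}H)^2]$ in a self-adjoint direction $H$.
In particular, it is concave.

If $X\in\cA$ is positive, then $(\mu_t(X))_{0<t<1}$ denotes its generalized singular value function \cite{FK}.
This function is decreasing, and $\E[f(X)]=\int_0^1f(\mu_t(X))\,\dd t$ for continuous $f$.
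If $f$ is also nonnegative and increasing, then $\mu_t(f(X))=f(\mu_t(X))$.
The next lemma is the tracial form of a determinant inequality of Fiedler \cite{Fiedler}.

\begin{lem}\label{lem.Fiedler}
If $X,Y\in\cA$ are positive and invertible, then
\[
\E[\log(X+Y)]\ge\int_0^1\log\big(\mu_t(X)+\mu_t(Y)\big)\,\dd t.
\]
\end{lem}

\begin{proof}
By \cite[Thm.\ 4.4]{FK}, $\int_0^s\mu_t(X+Y)\,\dd t\le\int_0^s(\mu_t(X)+\mu_t(Y))\,\dd t$ for $0\le s\le1$.
Equality holds at $s=1$ because $\E$ is linear.
Apply the Hardy--Littlewood--P\'olya majorization inequality to the concave function $\log$.
\end{proof}

We also need the duality between Doob's inequality and its dual form.

\begin{fact}[{\cite{Junge}; see also \cite[\S2]{JX2007}}]\label{fact.dual}
Let $p,q\in(1,\infty)$ be conjugate exponents.
If $x_0,\ldots,x_N\in L^p(\cA)$ are positive, then
\[
\inf\big\{\norm{y}_p:y\ge x_n\text{ for all }n\big\}=\sup\Big\{\sum_n\E[x_na_n]:a_n\ge0,\ \Big\|\sum_na_n\Big\|_q\le1\Big\}.
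\]
\end{fact}

\subsection{A scalar estimate}

\begin{nota}\label{nota.m}
From here through Section \ref{sec.test}, fix $p\in(1,2)$, and write
\[
q\coloneqq\frac{p}{p-1},\qquad\theta\coloneqq\frac{\pi}{2p},\qquad m(\dd\lambda)\coloneqq\frac{\sin(\pi(p-1))}{\pi}\,\lambda^{p-1}\,\dd\lambda\quad(\lambda>0).
\]
Then $c_q=\sec^2\theta$.
Also, write $\omega(\lambda)\coloneqq\min\{\lambda^{-1},\lambda^{-2}\}$.
\end{nota}

Since $1<p<2$, the function $\omega$ is $m$-integrable, but $\lambda^{-1}$ is not.
The normalization of $m$ gives the standard formulas
\begin{equation}\label{eq.powers}
w^{p-1}=\int\Big(\frac1\lambda-\frac1{\lambda+w}\Big)\,m(\dd\lambda)\quad\text{and}\quad\frac{w^p}{p}=\int\Big(\frac w\lambda-\log\Big(1+\frac w\lambda\Big)\Big)\,m(\dd\lambda)
\end{equation}
for $w\in\C\setminus(-\infty,0]$.

\begin{lem}\label{lem.scalar}
If $x>0$, then
\[
h(x)\coloneqq\int\Big(\log\Big(1+\frac{2\cos\theta}{\lambda}+\frac{x}{\lambda^2}\Big)-\frac{2\cos\theta}{\lambda}\Big)\,m(\dd\lambda)\ge\frac{p+1}{p}\,\big(x^{\frac{p}{p+1}}-1\big)\cot\theta.
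\]
\end{lem}

\begin{proof}
Write $Q\coloneqq\lambda^2+2\lambda\cos\theta+x$, so that $h'(x)=\int Q^{-1}\,\dd m$ and $h''(x)=-\int Q^{-2}\,\dd m$.
When $x=1$, we have $Q=|\lambda+e^{i\theta}|^2$.
Put $w=e^{i\theta}$ in \eqref{eq.powers}.
The real part of the second formula and the imaginary part of the first give
\[
h(1)=-\frac2p\cos(p\theta)=0\qquad\text{and}\qquad h'(1)=\frac{\sin((p-1)\theta)}{\sin\theta}=\cot\theta.
\]
Next, $\lambda^p/Q$ vanishes at $0$ and $\infty$.
Integrating its derivative and using $\cos\theta>0$, we obtain
\[
p\,h'(x)=\int\frac{2\lambda^2+2\lambda\cos\theta}{Q^2}\,\dd m\le\int\frac{2Q-2x}{Q^2}\,\dd m=2h'(x)+2xh''(x).
\]
Since $1-p/2\le1/(p+1)$, it follows that $xh''(x)\ge-h'(x)/(p+1)$.
In other words, $x^{1/(p+1)}h'(x)$ is increasing.
Thus, $h'(x)-x^{-1/(p+1)}\cot\theta$ is nonpositive on $(0,1]$ and nonnegative on $[1,\infty)$.
Integrating from $1$ to $x$ completes the proof.
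\end{proof}

\section{A function of two noncommuting variables}\label{sec.pot}

\subsection{Definition and derivatives}

Fix $\e\in(0,1]$, and write $\delta\coloneqq(\e^{q-1}\cos\theta)^{p+1}/\sin\theta$.
These parameters only keep our operators invertible, and they will eventually tend to zero.

\begin{defi}\label{def.G}
Call $(A,K)\in\cA^2$ \textbf{admissible} if $A\ge\e$ and $K\ge\e^{q-1}$.
Call $(U,V)\in\cA^2$ a \textbf{control} if $U\ge0$ and $V\ge\delta$.
For such pairs and $\lambda>0$, define
\begin{align*}
Q_\lambda&\coloneqq\lambda^2A+\lambda U+V,\\
\ell_\lambda(A,U,V)&\coloneqq\E\big[\log Q_\lambda-\log(\lambda^2A)-\lambda^{-1}A^{-1}U\big],\\
J(A,K;U,V)&\coloneqq\E[U]-\E\big[K^{-1}(V-\delta)\big]+\int\ell_\lambda(A,U,V)\,m(\dd\lambda).
\end{align*}
Finally, $G(A,K)=G_\e(A,K)$ is the supremum of $J(A,K;U,V)$ over all controls.
\end{defi}

The gradients of $\ell_\lambda$ in $V$, $U$, and $A$, with respect to the trace pairing, are $D_\lambda$, $-R_\lambda$, and $\Gamma_\lambda$, where
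\begin{equation}\label{eq.grad}
D_\lambda\coloneqq Q_\lambda^{-1},\qquad R_\lambda\coloneqq\lambda^{-1}A^{-1}-\lambda Q_\lambda^{-1},\qquad\Gamma_\lambda\coloneqq\lambda^2Q_\lambda^{-1}-A^{-1}+\lambda^{-1}A^{-1}UA^{-1}.
\end{equation}
We write $D$, $R$, and $\Gamma$ for their integrals against $m$.
The next lemma shows that these integrals converge and permits differentiation under the integral sign.

\begin{lem}\label{lem.bounds}
Suppose $A\ge\e$ and $(U,V)$ is a control.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item\label{item.dom} The quantities $|\ell_\lambda|$, $\norm{D_\lambda}$, $\norm{R_\lambda}$, and $\norm{\Gamma_\lambda}$ are $O(\omega(\lambda))$, uniformly for $(A,U,V)$ in norm-bounded sets.
\item\label{item.Taylor} If $H\in\cA$ is self-adjoint and $A-H\ge\e$, then
\[
\int\big(\ell_\lambda(A,U,V)-\ell_\lambda(A-H,U,V)\big)\,m(\dd\lambda)\le\E[\Gamma H]+C\norm{H}^2,
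\]
where $\Gamma$ is evaluated at $(A,U,V)$, and $C$ depends only on $p$, $\e$, and an upper bound for $\norm U$.
\end{enumerate}
\end{lem}

It will be important that $C$ does not depend on $V$.

\begin{proof}
Write $X\coloneqq U/\lambda$ and $Y\coloneqq V/\lambda^2$.
Then $\ell_\lambda=\varphi(A)+\psi(A)$, where
\begin{align}
\varphi(A)&\coloneqq\E[\log(A+X+Y)-\log(A+X)],\notag\\
\psi(A)&\coloneqq\int_0^1\E\big[X\big((A+sX)^{-1}-A^{-1}\big)\big]\,\dd s=-\int_0^1s\,\E\big[XA^{-1}X(A+sX)^{-1}\big]\,\dd s.\label{eq.psi}
\end{align}

\ref{item.dom}
We have $0\le\varphi(A)\le\log(1+\norm{Y}/\e)=O(\omega(\lambda))$.
The two expressions in \eqref{eq.psi} are $O(\lambda^{-1})$ and $O(\lambda^{-2})$, respectively.
For $\lambda\le1$, the bounds on the operators in \eqref{eq.grad} follow from $Q_\lambda\ge\delta$.
For $\lambda\ge1$, they follow from the resolvent expansion
\[
\lambda^2Q_\lambda^{-1}=(A+X+Y)^{-1}=A^{-1}-A^{-1}XA^{-1}+O(\lambda^{-2}).
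\]

\ref{item.Taylor}
Let $A_t\coloneqq A-tH$, so that $A_t\ge\e$ for $0\le t\le1$.
If $P_1\coloneqq(A_t+X)^{-1}$ and $P_2\coloneqq(A_t+X+Y)^{-1}$, then $P_1\ge P_2\ge0$, and so
\[
\frac{\dd^2}{\dd t^2}\varphi(A_t)=\E[P_1HP_1H]-\E[P_2HP_2H]=\E\big[(P_1-P_2)H(P_1+P_2)H\big]\ge0.
\]
The $k^{\text{th}}$ derivative of $(A_t+sX)^{-1}$ in $t$ has norm at most $k!\,\e^{-k-1}\norm{H}^k$.
Differentiating each expression in \eqref{eq.psi} therefore gives
\[
\Big|\frac{\dd^2}{\dd t^2}\psi(A_t)\Big|\le\min\bigg\{\frac{4\norm U}{\e^3\lambda},\frac{3\norm U^2}{\e^4\lambda^2}\bigg\}\norm H^2\eqqcolon C_\lambda\norm H^2.
\]
By Taylor's theorem, $\ell_\lambda(A-H,U,V)\ge\ell_\lambda(A,U,V)-\E[\Gamma_\lambda H]-C_\lambda\norm H^2/2$.
Since $C_\lambda$ is $m$-integrable, the result follows.
\end{proof}

\subsection{Adapted maximizers}

We now show that the supremum defining $G$ is attained in any von Neumann subalgebra containing $A$ and $K$.

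\begin{prop}\label{prop.max}
Let $\cB\subseteq\cA$ be a unital von Neumann subalgebra.
Suppose $(A,K)\in\cB^2$ is admissible and $\norm A\le L$.
There exists a control $(U,V)\in\cB^2$ such that
\begin{equation}\label{eq.KKT}
R\ge1,\qquad RU=U,\qquad D\le K^{-1},\qquad(K^{-1}-D)(V-\delta)=0.
\end{equation}
The norm of $U$ is bounded by a constant depending only on $p$ and $L$.
Moreover, $D$ is invertible, $\widehat K\coloneqq D^{-1}$ belongs to $\cB$, $\widehat K\ge K$, and
\begin{equation}\label{eq.neutral}
G(A,\widehat K)=G(A,K)=J(A,K;U,V).
\end{equation}
\end{prop}

\begin{proof}
By the monotone and dominated convergence theorems, we may choose $L_1=L_1(p,L)>0$ and $L_0>\delta$ such that
\begin{equation}\label{eq.box}
\int\Big(\frac1{L\lambda}-\frac1{L_1}\Big)_+\,m(\dd\lambda)>1\qquad\text{and}\qquad\int\frac{m(\dd\lambda)}{\e\lambda^2+L_0}<\frac1{\norm K}.
\end{equation}
The set of $(U,V)\in\cB^2$ with $0\le U\le L_1$ and $\delta\le V\le L_0$ is closed, bounded, and convex in $L^2(\cB)^2$.
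On this set, $J(A,K;\cdot,\cdot)$ is concave.
Its gradient $(1-R,D-K^{-1})$ is uniformly bounded by Lemma \ref{lem.bounds}\ref{item.dom}, so it is also $L^2$-continuous.
It is therefore weakly upper semicontinuous and attains its maximum at some $(U,V)$.

To interpret the first-order conditions, suppose $T,Z\in\cB$ are self-adjoint, $a\le Z\le b$ for some scalars $a<b$, and $\E[T(Z'-Z)]\le0$ whenever $Z'\in\cB$ and $a\le Z'\le b$.
Let $e$ be the support projection of $T_+$.
Taking $Z'=a+(b-a)e$ gives $\E[T_+(b-Z)]+\E[T_-(Z-a)]\le0$.
Each term is the trace of a product of two positive operators, so both products vanish.
Thus,
\begin{equation}\label{eq.slack}
Ze=be\qquad\text{and}\qquad T_-(Z-a)=0.
\end{equation}

First, apply this with $T=1-R$ and $Z=U$, so that $Ue=L_1e$.
Since $Q_\lambda\ge\lambda^2A$, we have $R_\lambda\ge0$.
Since $Q_\lambda\ge\lambda(\e\lambda+U)$, we also have $R_\lambda\ge(L\lambda)^{-1}-(\e\lambda+U)^{-1}$.
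Hence,
\[
eR_\lambda e\ge\Big(\frac1{L\lambda}-\frac1{L_1}\Big)_+e.
\]
By \eqref{eq.box}, $T_+=e(1-R)e\le0$.
Thus, $T_+=0$, and \eqref{eq.slack} yields the first two relations in \eqref{eq.KKT}.

Next, take $T=D-K^{-1}$ and $Z=V$, so that the corresponding projection satisfies $Ve=L_0e$.
Since $Q_\lambda\ge\e\lambda^2+V$, we have $eD_\lambda e\le(\e\lambda^2+L_0)^{-1}e$.
Again, \eqref{eq.box} gives $T_+=eTe\le0$, and the last two relations in \eqref{eq.KKT} follow.

The operator $D\in\cB$ is invertible because $D\ge\int\norm{Q_\lambda}^{-1}\,m(\dd\lambda)>0$, and $D\le K^{-1}$ implies $\widehat K\ge K$.
Finally, let $K'\in\{K,\widehat K\}$, and let $(U',V')\in\cA^2$ be any control.
By concavity and \eqref{eq.KKT},
\begin{align*}
J(A,K';U',V')-J(A,K';U,V)&\le\E[(1-R)(U'-U)]+\E\big[(D-(K')^{-1})(V'-V)\big]\\
&=\E[(1-R)U']+\E\big[(D-(K')^{-1})(V'-\delta)\big]\le0.
\end{align*}
Thus, $G(A,K')=J(A,K';U,V)$.
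By the last relation in \eqref{eq.KKT}, this value is the same for both choices of $K'$.
\end{proof}

\subsection{A one-sided It\^o formula}

Equation \eqref{eq.neutral} says that raising $K$ to $\widehat K$ leaves $G$ unchanged.
The following lemma says that $\widehat K$ is large enough for our purposes.

\begin{lem}\label{lem.key}
In the setting of Proposition \ref{prop.max}, $\Gamma\le\widehat K$.
\end{lem}

\begin{proof}
Write $S\coloneqq UA^{-1}$.
Since $\lambda+S=(\lambda A+U)A^{-1}$ and $Q_\lambda\ge\lambda(\lambda A+U)$,
\[
(\lambda+S)^*Q_\lambda^{-1}(\lambda+S)\le\lambda^{-1}A^{-1}(\lambda A+U)A^{-1}=A^{-1}+\lambda^{-1}A^{-1}UA^{-1}.
\]
Expanding the definitions in \eqref{eq.grad}, we conclude that
\[
S^*R_\lambda+R_\lambda S-S^*D_\lambda S-\Gamma_\lambda=A^{-1}+\lambda^{-1}A^{-1}UA^{-1}-(\lambda+S)^*Q_\lambda^{-1}(\lambda+S)\ge0.
\]
Now integrate against $m$.
Since $RU=U$, we have $RS=S$.
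Therefore,
\[
\Gamma\le S^*+S-S^*DS=D^{-1}-(D^{-1}-S)^*D(D^{-1}-S)\le D^{-1}.\qedhere
\]
\end{proof}

\begin{thm}[One-sided It\^o formula]\label{thm.step}
Let $\cB\subseteq\cA$ be a unital von Neumann subalgebra.
Suppose $(A,K)\in\cB^2$ is admissible, $H\in\cB$ is positive, and $\norm{A+H}\le L$.
There exists a $\widehat K\in\cB$ such that $\widehat K\ge K$ and
\[
G(A+H,\widehat K)\le G(A,K)+\E\big[\widehat KH\big]+C\norm H^2,
\]
where $C$ depends only on $p$, $\e$, and $L$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop.max} to $(A+H,K)$ to obtain $U$, $V$, and $\widehat K$, and evaluate $\Gamma$ at $(A+H,U,V)$.
By \eqref{eq.neutral} and Lemma \ref{lem.bounds}\ref{item.Taylor},
\[
G(A+H,\widehat K)=J(A+H,K;U,V)\le J(A,K;U,V)+\E[\Gamma H]+C\norm H^2.
\]
The constant has the stated dependence because $\norm U\le L_1(p,L)$.
The first term on the right is at most $G(A,K)$ by definition, and the second is at most $\E[\widehat KH]$ by Lemma \ref{lem.key}.
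\end{proof}

\subsection{Initial and terminal estimates}

\begin{lem}\label{lem.initial}
There is a finite constant $\gamma$, depending only on $p$, such that $G_\e(\e,\e^{q-1})=\gamma\e^q$.
\end{lem}

\begin{proof}
Note that $(q-1)p=q$ and that $\delta$ is a constant multiple of $\e^{2q-1}$.
The substitutions $U=\e^qU'$, $V=\e^{2q-1}V'$, and $\lambda=\e^{q-1}\lambda'$ therefore give $G_\e(\e,\e^{q-1})=\e^qG_1(1,1)$.
By Proposition \ref{prop.max} with $\cB=\C$, the number $G_1(1,1)$ is finite and does not depend on $\cA$.
\end{proof}

\begin{prop}\label{prop.lower}
If $(A,K)$ is admissible, then
\[
G(A,K)\ge\Phi(A,K)\coloneqq\cot\theta\,\bigg(\frac{(\cos\theta)^p}{p}\norm K_p^p+\frac{(\sin\theta)^q}{q}\norm A_q^q\bigg).
\]
\end{prop}

\begin{proof}
Define increasing functions on $(0,\infty)$ by
\[
u(a)\coloneqq2(a\sin\theta)^q\cot\theta\qquad\text{and}\qquad v(k)\coloneqq\frac{(k\cos\theta)^{p+1}}{\sin\theta}.
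\]
Since $v(\e^{q-1})=\delta$, the pair $(u(A),v(K))$ is a control.
Write $a_t\coloneqq\mu_t(A)$ and $k_t\coloneqq\mu_t(K)$.
Lemma \ref{lem.Fiedler}, applied to $\lambda^2A+\lambda u(A)$ and $v(K)$, gives
\[
\ell_\lambda\big(A,u(A),v(K)\big)\ge\int_0^1\ell_\lambda\big(a_t,u(a_t),v(k_t)\big)\,\dd t.
\]
Discarding the positive term $\delta\,\E[K^{-1}]$ in $J$ and using Fubini's theorem, we get
\begin{equation}\label{eq.rearr}
G(A,K)\ge\int_0^1g(a_t,k_t)\,\dd t,\quad\text{where}\quad g(a,k)\coloneqq u(a)-\frac{v(k)}{k}+\int\ell_\lambda\big(a,u(a),v(k)\big)\,m(\dd\lambda).
\end{equation}

To estimate $g$, put $\rho\coloneqq(a\sin\theta)^{q-1}$, $\sigma\coloneqq k\cos\theta$, and $x\coloneqq(\sigma/\rho)^{p+1}$.
Then $a\sin\theta=\rho^{p-1}$, so
\[
u(a)=2\rho^p\cot\theta,\qquad\frac{v(k)}{k}=\sigma^p\cot\theta,\qquad\frac{u(a)}{a}=2\rho\cos\theta,\qquad\frac{v(k)}{a}=\rho^2x.
\]
After the substitution $\lambda=\rho\lambda'$, the integral in the definition of $g$ becomes $\rho^ph(x)$.
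By Lemma \ref{lem.scalar},
\[
g(a,k)\ge\cot\theta\,\Big(2\rho^p-\sigma^p+\frac{p+1}{p}(\sigma^p-\rho^p)\Big)=\cot\theta\,\Big(\frac{\sigma^p}{p}+\frac{\rho^p}{q}\Big).
\]
Since $\rho^p=(a\sin\theta)^q$, inserting this into \eqref{eq.rearr} completes the proof.
\end{proof}

\section{The inequalities}\label{sec.upper}

\subsection{Construction of the test process}\label{sec.test}

We can now build the replacement for $A_n^{q-1}$ promised in Section \ref{sec.phil}.

\begin{prop}\label{prop.test}
Suppose $0=A_{-1}\le A_0\le\cdots\le A_N$ and $A_n\in\cA_n$ for $0\le n\le N$.
For each $\eta>0$, there exist $K_n\in\cA_n$ such that $0\le K_0\le\cdots\le K_N$ and
\[
\Phi(A_N,K_N)\le\sum_{n=0}^N\E[K_n\,\Delta A_n]+\eta.
\]
\end{prop}

\begin{proof}
Fix $\e\in(0,1]$ and a positive integer $j$, and let $L\coloneqq1+\norm{A_N}$.
Start from the admissible pair $(\e,\e^{q-1})$.
For $n=0,\ldots,N$ in turn, apply Theorem \ref{thm.step} $j$ times with $\cB=\cA_n$ and $H=\Delta A_n/j$.
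Each time, replace the current pair $(A,K)$ with $(A+H,\widehat K)$.
After stage $n$, the current pair has the form $(\e+A_n,K_n)$ with $K_n\in\cA_n$.

The second coordinate never decreases, so every $\widehat K$ produced during stage $n$ is at most $K_n$.
Summing the estimates from Theorem \ref{thm.step} and using Lemma \ref{lem.initial}, we obtain
\[
G_\e(\e+A_N,K_N)\le\gamma\e^q+\sum_{n=0}^N\E[K_n\,\Delta A_n]+\frac Cj\sum_{n=0}^N\norm{\Delta A_n}^2,
\]
where $C$ does not depend on $j$.
By Proposition \ref{prop.lower}, the left-hand side is at least $\Phi(\e+A_N,K_N)\ge\Phi(A_N,K_N)$.
It remains to choose $\e$ small and then $j$ large.
\end{proof}

\subsection{A sharp Garsia--Neveu inequality}

All our upper bounds are consequences of the following result.

\begin{thm}\label{thm.Garsia}
Let $1<q<\infty$.
Suppose $0=A_{-1}\le A_0\le\cdots\le A_N$ and $A_n\in L^q(\cA_n)$ for $0\le n\le N$.
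If $B\in L^q(\cA)$ is positive and
\begin{equation}\label{eq.hyp}
\E_n[A_N-A_{n-1}]\le\E_n[B]\qquad(n=0,\ldots,N),
\end{equation}
then $\norm{A_N}_q\le c_q\norm B_q$.
\end{thm}

\begin{proof}
Replacing each increment $\Delta A_n$ with its truncation $\min\{\Delta A_n,k\}$, defined by functional calculus, preserves the hypotheses.
Since the truncations converge in $L^q$ as $k\to\infty$, we may assume that each $A_n$ is bounded.

Suppose $K_n\in\cA_n$ and $0=K_{-1}\le K_0\le\cdots\le K_N$, and let $p$ be conjugate to $q$.
Summation by parts and \eqref{eq.hyp} give
\begin{equation}\label{eq.Abel}
\sum_{n=0}^N\E[K_n\,\Delta A_n]=\sum_{n=0}^N\E[\Delta K_n\,(A_N-A_{n-1})]\le\sum_{n=0}^N\E[\Delta K_n\,B]\le\norm{K_N}_p\norm B_q.
\end{equation}

If $q\le2$, we use the known argument: take $K_n\coloneqq A_n^{q-1}$, which increases by the L\"owner--Heinz theorem.
By the convexity of $X\mapsto\E[X^q]$, we have $\E[A_n^q]-\E[A_{n-1}^q]\le q\,\E[K_n\,\Delta A_n]$.
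Hence, \eqref{eq.Abel} yields $\norm{A_N}_q^q\le q\norm{A_N}_q^{q-1}\norm B_q$.

If $q>2$, take the process from Proposition \ref{prop.test}.
By \eqref{eq.Abel} and Young's inequality,
\begin{align*}
\Phi(A_N,K_N)-\eta&\le\cot\theta\,\big(\norm{K_N}_p\cos\theta\big)\bigg(\frac{\sin\theta}{\cos^2\theta}\norm B_q\bigg)\\
&\le\cot\theta\,\bigg(\frac{(\cos\theta)^p}{p}\norm{K_N}_p^p+\frac{(\sin\theta)^q}{q}\bigg(\frac{\norm B_q}{\cos^2\theta}\bigg)^q\bigg).
\end{align*}
The terms involving $K_N$ on the two sides are equal and finite, so they cancel.
Letting $\eta\to0$, we get $\norm{A_N}_q\le\norm B_q/\cos^2\theta=c_q\norm B_q$.
\end{proof}

\subsection{Application: Doob's inequality}

\begin{proof}[Proof of the inequality in Theorem \ref{thm.dual}]
Apply Theorem \ref{thm.Garsia} with $A_n\coloneqq\sum_{k\le n}\E_k[a_k]$ and $B\coloneqq\sum_ka_k$.
The tower property gives $\E_n[A_N-A_{n-1}]=\sum_{k\ge n}\E_n[a_k]\le\E_n[B]$, as required.
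\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm.Doob}]
Let $q\ge2$ be conjugate to $p$, so that $c_q=\sec^2(\pi/2p)$.
If $a_0,\ldots,a_N\in L^q(\cA)$ are positive, then
\begin{equation}\label{eq.pair}
\sum_n\E\big[\E_n[x]\,a_n\big]=\E\Big[x\sum_n\E_n[a_n]\Big].
\end{equation}
By Theorem \ref{thm.dual}, this is at most $c_q\norm x_p\norm{\sum_na_n}_q$.
For each $N\ge1$, Fact \ref{fact.dual} therefore provides a $y_N$ that dominates $\E_0[x],\ldots,\E_N[x]$ and satisfies $\norm{y_N}_p\le c_q\norm x_p+1/N$.
The space $L^p(\cA)$ is reflexive, and its positive cone is weakly closed.
Any weak cluster point $y$ of $(y_N)$ thus has the desired properties.
\end{proof}

\begin{rem}
The same constant works for non-positive $x$ in the factorized formulation of \cite{Junge}.
Let $y_1$ and $y_2$ be the majorants that Theorem \ref{thm.Doob} gives for $|x^*|$ and $|x|$.
By complete positivity, $\left(\begin{smallmatrix}y_1&\E_n[x]\\ \E_n[x]^*&y_2\end{smallmatrix}\right)\ge0$.
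Hence, $\E_n[x]=y_1^{1/2}w_ny_2^{1/2}$ for some contractions $w_n\in\cA$.
\end{rem}

\subsection{Application: Square functions and quadratic variation}

\begin{proof}[Proof of the inequalities in Theorem \ref{thm.square}]
If $r\ge4$, then $c_{r/2}=\csc^2(\pi/r)$.

\ref{item.Stein}
For $r\ge4$, combine Theorem \ref{thm.dual} with the Kadison--Schwarz inequality $\E_n[z_n]\E_n[z_n]^*\le\E_n[z_nz_n^*]$.
The row spaces with conjugate exponents are isometrically dual under the pairing $\sum_n\E[z_nw_n^*]$; see \cite{PX}.
The map $(z_n)\mapsto(\E_n[z_n])$ is self-adjoint for this pairing, and $\csc(\pi/r)$ is unchanged when $r$ is replaced with its conjugate.
This gives the case $r\le4/3$.

\ref{item.cond}
We may assume $N\ge1$.
For $0\le n\le N-1$, define
\[
A_n\coloneqq x_0x_0^*+\sum_{k=1}^{n+1}\E_{k-1}[\Delta x_k\,\Delta x_k^*]\in L^{r/2}(\cA_n),
\]
and let $B\coloneqq x_Nx_N^*$.
By the martingale property, $\E_0[A_{N-1}]=\E_0[B]$, and
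\[
\E_n[A_{N-1}-A_{n-1}]=\E_n[B]-x_nx_n^*\qquad(1\le n\le N-1).
\]
Theorem \ref{thm.Garsia} now applies with $q=r/2$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm.BDG}]
It is proved in \cite[\S5.3]{JKN} that if $M\in\tM$, then
\[
\sum_{k=1}^N\E\big[(M(t_k)-M(t_{k-1}))(M(t_k)-M(t_{k-1}))^*\mid\cA_{t_{k-1}}\big]\longrightarrow\int_0^t\dd M(s)\,\dd M^*(s)
\]
in $L^1$ as the mesh of the partition $0=t_0<\cdots<t_N=t$ tends to zero.
Apply Theorem \ref{thm.square}\ref{item.cond} to $(M(t_k))_{k=0}^N$.
The bound passes to the limit because, by duality, the $L^{r/2}$ norm is lower semicontinuous under $L^1$-convergence.
\end{proof}

\section{Sharpness}\label{sec.sharp}

The examples below use the link between martingales and triangular truncation exploited by Junge and Xu \cite{JX2005}.
We include the details in order to track the exact constants.

\subsection{Triangular truncation}

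Equip $\mathrm{M}_d(\C)$ with its normalized trace.
For $Z\in\mathrm{M}_d(\C)$ and $s\in\{0,1\}$, let $T_sZ$ be the matrix obtained by keeping the entries $Z_{ij}$ with $j-i\ge s$ and replacing the others with zero.

\begin{lem}\label{lem.tri}
If $1<r<\infty$ and $s\in\{0,1\}$, then the supremum of $\norm{T_sZ}_r/\norm Z_r$ over all $d$ and all nonzero $Z\in\mathrm{M}_d(\C)$ is at least $\csc(\pi/r)$.
\end{lem}

\begin{proof}
For a trigonometric polynomial $f$, let $Z_d(f)\coloneqq(\hat f(j-i))_{i,j=1}^d$.
This Toeplitz matrix differs from a circulant matrix with eigenvalues $f(e^{2\pi ik/d})$ by a matrix whose rank and norm are bounded independently of $d$.
Hence, $\norm{Z_d(f)}_r\to\norm f_{L^r(\mathbb{T})}$ as $d\to\infty$.
Also, $T_sZ_d(f)=Z_d(\Pi_sf)$, where $\Pi_s$ keeps the frequencies that are at least $s$.
The Riesz projection $\Pi_0$ has norm $\csc(\pi/r)$ on $L^r(\mathbb{T})$ by \cite{HV}; the lower bound we need goes back to Gohberg and Krupnik.
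The projection $\Pi_1$ has the same norm, since it is conjugate to $\Pi_0$ by a shift of frequencies.
The density of trigonometric polynomials completes the proof.
\end{proof}

\subsection{Examples: Discrete time}

Let $e_1,\ldots,e_d\in\mathrm{M}_d(\C)$ be the diagonal matrix units, and write $P_k\coloneqq e_1+\cdots+e_k$.
Consider the filtration whose conditional expectations are
\[
\E_k[Z]=P_kZP_k+\sum_{j>k}e_jZe_j\qquad(0\le k\le d).
\]

\begin{proof}[Proof of sharpness in Theorems \ref{thm.Doob}--\ref{thm.square}]
Let $Z\in\mathrm{M}_d(\C)$ and $z_k\coloneqq Ze_k$ for $1\le k\le d$.
Then $\E_k[z_k]=P_kZe_k$, so
\[
\sum_kz_kz_k^*=ZZ^*\qquad\text{and}\qquad\sum_k\E_k[z_kz_k^*]\ge\sum_k\E_k[z_k]\,\E_k[z_k]^*=(T_0Z)(T_0Z)^*.
\]
By Lemma \ref{lem.tri}, any valid constant in Theorem \ref{thm.square}\ref{item.Stein} is at least $\csc(\pi/r)$, and any valid constant in Theorem \ref{thm.dual} is at least $\csc^2(\pi/2q)$.

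If \eqref{eq.NCDoob} holds for a filtration with constant $C$, then \eqref{eq.pair} and H\"older's inequality give the dual inequality for that filtration with the same constant.
Thus, the constant in Theorem \ref{thm.Doob} is best.
For $q\le2$, the constant $q$ in Theorem \ref{thm.dual} is best because a smaller one would, by Fact \ref{fact.dual}, improve the classical inequality \eqref{eq.clDoob}.

Finally, the martingale $x_k\coloneqq\E_k[Z]$ ends at $x_d=Z$ and has increments
\[
h_k\coloneqq P_{k-1}Ze_k+e_kZP_{k-1}\qquad(1\le k\le d).
\]
Since $P_{k-1}e_k=0$,
\[
h_kh_k^*=P_{k-1}Ze_kZ^*P_{k-1}+e_kZP_{k-1}Z^*e_k.
\]
This operator belongs to $\cA_{k-1}$, and therefore
\begin{equation}\label{eq.hooks}
\sum_k\E_{k-1}[h_kh_k^*]=\sum_kh_kh_k^*\ge(T_1Z)(T_1Z)^*.
\end{equation}
Lemma \ref{lem.tri} now shows that the constant in Theorem \ref{thm.square}\ref{item.cond} is best.
\end{proof}

\subsection{Examples: Continuous time}

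\begin{proof}[Proof of sharpness in Theorem \ref{thm.BDG}]
Keep $Z$, $x_0$, and $h_k$ from the previous proof.
Let $W$ be a standard real Brownian motion on a probability space $(\Omega,P)$ with its usual filtration.
We work in $L^\infty(\Omega;\mathrm{M}_d(\C))$ with the induced filtration and the expected normalized trace.

Set $\tau_0\coloneqq0$, and let $\tau_k$ be the first time after $\tau_{k-1}$ at which $|W-W_{\tau_{k-1}}|=1$.
Then $\tau_k-\tau_{k-1}$ has mean one, and $\xi_k\coloneqq W_{\tau_k}-W_{\tau_{k-1}}$ is a sign.
Define $S_k\coloneqq\operatorname{diag}(\xi_1,\ldots,\xi_k,1,\ldots,1)$ and
\[
M(t)\coloneqq x_0+\sum_{k=1}^d\big(W_{t\wedge\tau_k}-W_{t\wedge\tau_{k-1}}\big)\,S_{k-1}h_kS_{k-1}.
\]
This is a bounded stochastic integral with locally H\"older continuous paths.
Stopping it when its H\"older seminorm becomes large, as in \cite[\S3.2]{JKN}, shows that $M\in\tM$.
Comparing entries gives $M(\infty)=S_dZS_d$, so $\norm{M(t)}_r\le\norm Z_r$ for all $t$.

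Since $h_kh_k^*$ commutes with $e_j$ for every $j\ge k$, the quadratic variation of $M$ is
\[
\int_0^t\dd M(s)\,\dd M^*(s)=S_d\Big(\sum_{k=1}^d(t\wedge\tau_k-t\wedge\tau_{k-1})\,h_kh_k^*\Big)S_d.
\]
By unitary invariance, Jensen's inequality for $P$, and \eqref{eq.hooks},
\[
\liminf_{t\to\infty}\Big\|\int_0^t\dd M(s)\,\dd M^*(s)\Big\|_{\frac r2}\ge\Big\|\sum_{k=1}^dh_kh_k^*\Big\|_{\frac r2}\ge\norm{T_1Z}_r^2.
\]
An appeal to Lemma \ref{lem.tri} completes the proof.
\end{proof}

\appendix
\section{Notation index}\label{sec.nota}

\begin{tabbing}
$Q_\lambda$, $\ell_\lambda$, $J$, $G$\qquad\qquad\=\kill
$\E$, $\E_n$, $c_q$\>trace, conditional expectation, best dual Doob constant; \S\ref{sec.main}\\
$\tM$\>$L^2$-limits of norm-continuous martingales; \S\ref{sec.main}\\
$\mu_t(X)$\>generalized singular values; \S\ref{sec.prelim}\\
$\theta$, $m$, $\omega$\>angle, measure, and dominating function attached to $p$; Nota.\ \ref{nota.m}\\
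$Q_\lambda$, $\ell_\lambda$, $J$, $G$\>the variational problem and its value; Def.\ \ref{def.G}\\
$D$, $R$, $\Gamma$\>integrated gradients; Eq.\ \eqref{eq.grad}\\
$\Phi$\>lower bound for $G$; Prop.\ \ref{prop.lower}\\
$T_0$, $T_1$\>triangular truncations; \S\ref{sec.sharp}
\end{tabbing}

\end{document}
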